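\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainagain}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\Nov}{\operatorname{Nov}}
\newcommand{\step}[1]{\vskip 4pt\noindent\emph{#1}}

\begin{document}

\title[Geometrically finite subgroups of virtual fibers]{Geometrically finite subgroups of virtual fibers in arithmetic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

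\begin{abstract}
Let $\Gamma<\Isom(\Hn)$, $n\ge 4$, be a uniform arithmetic lattice of simplest type. A virtual fiber of $\Gamma$ is a finitely generated kernel of a homomorphism from a finite index subgroup onto $\Z$. We show that a geometrically finite subgroup of $\Gamma$ is virtually contained in a virtual fiber exactly when its virtual cohomological dimension is at most $n-2$. We also find compact hyperbolic $n$-manifolds with totally geodesic boundary which fiber algebraically, with all boundary subgroups in the fiber. It follows that for every $n\ge4$ there is a finitely generated Kleinian group whose conformal boundary consists of infinitely many closed hyperbolic $(n-1)$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The finitely generated subgroups of a hyperbolic lattice come from two main sources. Geometrically finite subgroups are produced by combination theorems, and one has good control over them. Fiber subgroups are produced by virtual fibering theorems, which assert that a fiber exists and say little about what it contains. This paper concerns the relative form of the virtual fibering problem: which geometrically finite subgroups can be placed inside a fiber? We give a complete answer for uniform arithmetic lattices of simplest type in dimension at least four.

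A lattice $\Gamma<\Isom(\Hn)$ is \emph{arithmetic of simplest type} if it is commensurable to the integral orthogonal group of a quadratic form over a totally real number field, of signature $(n,1)$ at one real place and definite at the others. A subgroup $N<\Gamma$ is a \emph{virtual fiber} if it is finitely generated and is the kernel of a homomorphism from a finite index subgroup of $\Gamma$ onto $\Z$. A subgroup $\Delta$ is \emph{virtually contained} in $N$ if $\Delta\cap N$ has finite index in $\Delta$. We write $\Lambda(\Delta)\subset\Sn$ for the limit set of $\Delta$, and $\Omega(\Delta)$ for its complement.

\begin{thm}\label{thm:main}
Let $\Gamma<\Isom(\Hn)$, $n\ge4$, be a uniform arithmetic lattice of simplest type. For a geometrically finite subgroup $\Delta<\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Delta$ is virtually contained in a virtual fiber of $\Gamma$.
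\item $\Delta$ is virtually contained in an infinite finitely generated group which is normal and of infinite index in a finite index subgroup of $\Gamma$.
\item $\Omega(\Delta)$ is nonempty and connected.
\item $\vcd(\Delta)\le n-2$.
\end{enumerate}
\end{thm}

\noindent Thus the answer depends only on the isomorphism type of $\Delta$. Condition (4) holds for all geometrically finite free groups and surface groups, and for the fundamental groups of closed totally geodesic submanifolds of codimension at least two. It fails for a totally geodesic hypersurface. Our second theorem says that this obstruction disappears after cutting along the hypersurface.

\begin{thm}\label{thm:boundary}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, $n\ge4$, and let $\Sigma\subset M$ be a connected closed immersed totally geodesic hypersurface. Some finite cover of $M$ can be cut along a nonempty collection of disjoint embedded elevations of $\Sigma$ so that each resulting piece $X$ admits an epimorphism $\pi_1X\to\Z$ which has finitely generated kernel and vanishes on every component of $\partial X$.
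\end{thm}

The existence of virtual fibers is known. In dimension three it is Agol's virtual fibering theorem \cite{Agol08,Agol13}. Jankiewicz, Norin and Wise \cite{JNW} found virtual fibers in certain reflection lattices of $\mathbb H^4$. Kielak \cite{Kielak} proved that an infinite finitely generated virtually RFRS group has one if and only if its first $\ell^2$-Betti number vanishes, and this applies to our lattices because they are virtually special \cite{BHW,HW12}. That is the case $\Delta=\{1\}$ of Theorem \ref{thm:main}. The homomorphism in Kielak's theorem is a generic one on a deep finite index subgroup, so it cannot be expected to kill a subgroup chosen in advance. The closest relative results we know are the explicit cusped manifolds of Italiano, Martelli and Migliorini \cite{IMM}, in dimensions up to eight, whose fibers can contain cusp subgroups of maximal rank. We do not know of a place where the relative question is posed in print in the generality considered here.

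Theorem \ref{thm:boundary} bears on the Ahlfors finiteness theorem \cite{Ahlfors}. For a finitely generated Kleinian group $N$ acting on $\mathbb H^3$, that theorem says that $\Omega(N)/N$ has finitely many components and that each is of finite type. Kapovich and Potyagailo \cite{KP,Pot} showed that the second assertion fails in $\mathbb H^4$, where a component can have infinitely generated fundamental group; see \cite[Section 10]{Kap} for a survey. The following examples have only closed components, and violate the first assertion.

\begin{cor}\label{cor:ahlfors}
For every $n\ge4$ there is a finitely generated, torsion free, discrete group $N<\Isom(\Hn)$ without parabolic elements such that $\Omega(N)/N$ is conformally an infinite disjoint union of closed hyperbolic $(n-1)$-manifolds. The manifold $\Hn/N$ has infinitely many ends.
\end{cor}

\begin{proof}
Take $X$ from Theorem \ref{thm:boundary}, put $G=\pi_1X$, and let $N<G$ be the finitely generated kernel. Since $N$ is infinite and normal, $\Omega(N)=\Omega(G)$. This is a disjoint union of round balls, one behind each boundary hyperplane of the universal cover of $X$. The stabilizer of a ball in $G$ acts cocompactly on it and lies in $N$. So each component of $\Omega(N)/N$ is a copy of a component of $\partial X$, and $G/N\cong\Z$ permutes the components freely. The funnels facing them are distinct ends of $\Hn/N$.
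\end{proof}

Both theorems are proved by finding, in a finite cover, a connected union of closed totally geodesic hypersurfaces which avoids the convex core of $\Delta$ and carries the relevant fundamental group. The main tool for this is Shepherd's theorem on connected intersections \cite{Shepherd}. A Dehn filling makes $\Delta$ finite and leaves the hypersurface groups intact, and Kielak's theorem, applied in the filled group, fibers all the hypersurfaces at once. The idea of assembling a finitely generated kernel from the fibers of intersecting hypersurfaces goes back to \cite{KP} and \cite{BoMe}.

\section{Hyperplanes avoiding a convex hull}\label{sec:hyperplanes}

Both theorems are unaffected by passing to a finite index subgroup of $\Gamma$. By \cite{BHW,HW12} we may therefore assume from now on that $\Gamma$ is torsion free and is the fundamental group of a compact special cube complex. Its geometrically finite subgroups are its quasiconvex subgroups. We write $G_Z$ for the stabilizer of a set $Z$ in a group $G$, and call a hyperplane $V\subset\Hn$ \emph{rational} if $\Gamma_V$ acts cocompactly on $V$.

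\begin{prop}\label{prop:network}
Let $\Delta<\Gamma$ be a nontrivial geometrically finite subgroup of infinite index, and let $K\subset\Hn$ be the convex hull of $\Lambda(\Delta)$. Assume that either
\begin{enumerate}
\item[(a)] $\Omega(\Delta)$ is connected, or
\item[(b)] $K$ is a hyperplane.
\end{enumerate}
Then there are a finite index subgroup $\Gamma'\le\Gamma$ and a finite union $\Ac$ of $\Gamma$-orbits of rational hyperplanes with the following properties.
\begin{enumerate}
\item Distinct $\Gamma'$-translates of $K$ are disjoint.
\item Let $U=\Hn$ in case (a), and let $U$ be any component of $\Hn\setminus\Gamma'K$ in case (b). There is a nonempty $\Gamma'_U$-invariant family $\Gc\subset\Ac$ whose union is a connected subset of $U\setminus\Gamma'K$.
\end{enumerate}
\end{prop}

Hyperplanes defined over the ground field of the quadratic form are rational, so the rational hyperplanes are dense in the space of all hyperplanes. We denote closed balls by $B(x,r)$ and closed neighborhoods by $\Nc_r(Z)$.

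Call a nonempty closed set $Z\subset\Hn$ \emph{periodic} if $\Gamma_Z$ acts cocompactly on it. As $\Gamma$ is cocompact, this is equivalent to local finiteness of the family of translates of $Z$. We will use the following standard consequences, for periodic sets $Z,Z'$ and $r\ge0$. The elements $\gamma$ with $d(\gamma Z,Z')\le r$ form finitely many double cosets $\Gamma_{Z'}g\Gamma_Z$. The group $\Gamma_Z\cap\Gamma_{Z'}$ acts cocompactly on $\Nc_r(Z)\cap\Nc_r(Z')$, and in particular $d(Z,Z')$ is attained. If $Z$ and $Z'$ are convex and disjoint then $\Gamma_Z\cap\Gamma_{Z'}$ is trivial, because the axis of a nontrivial element would lie in both; in that case $\Nc_r(Z)\cap\Nc_r(Z')$ is compact.

\begin{lem}\label{lem:cosets}
Let $G\le\Gamma$ have finite index and let $r\ge0$. Let $Z_1,\dots,Z_m$ be periodic sets whose stabilizers $J_i=G_{Z_i}$ are quasiconvex. There is a finite index subgroup $G'\le G$ such that, for all $i,j$ and all $\gamma\in G'$,
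\[
d(\gamma Z_i,Z_j)\le r\quad\Longrightarrow\quad \gamma\in(G'\cap J_j)(G'\cap J_i).
\]
In particular there is a finite index normal subgroup of $G$ on which $d(\gamma Z_i,Z_j)\le r$ implies $\gamma\in J_jJ_i$.
\end{lem}

\begin{proof}
Choose a finite set $F\subset G$ containing $1$ such that, for $\gamma\in G$, the inequality $d(\gamma Z_i,Z_j)\le r$ implies $\gamma\in J_jFJ_i$. The group $G$ acts freely on a CAT(0) cube complex $Y$ with compact special quotient. Fix a vertex $y$. By \cite{Haglund}, $J_i$ acts cocompactly on a convex subcomplex $Y_i$, which after thickening contains $Fy$.

Shepherd's theorem \cite[Theorem 1.8]{Shepherd} says that, given finitely many based local isometries of finite cube complexes into a finite virtually special cube complex, there is a finite cover in which their based elevations are embedded and have connected intersections. Apply it to the maps $Y_i/J_i\to Y/G$, and let $Y/G'$ be the cover. Embeddedness means that an element $g\in G'$ with $gY_i\cap Y_i\ne\emptyset$ lies in $J_i$.

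Suppose that $\gamma\in G'$ and $d(\gamma Z_i,Z_j)\le r$. Write $\gamma=hfh'$ with $h\in J_j$, $f\in F$, $h'\in J_i$. The vertex $hfy$ lies in $Y_j\cap\gamma Y_i$. Join its image in $Y/G'$ to the base point by a path in the intersection of the two based elevations. The lift of this path stays in $Y_j\cap\gamma Y_i$ and ends at $gy$ for some $g\in G'$. Hence $g\in J_j$ and $\gamma^{-1}g\in J_i$, which gives the factorization. For the last assertion take the normal core of $G'$.
\end{proof}

A hyperplane which meets a translate of $K$ also travels far from it, and could obstruct our construction there. The next lemma limits this effect.

\begin{lem}\label{lem:sparse}
Let $K$ be a periodic convex set, let $\Ac$ be a finite union of $\Gamma$-orbits of rational hyperplanes, and let $R>0$. There is a finite index subgroup $\Gamma'\le\Gamma$ such that:
\begin{enumerate}
\item distinct $\Gamma'$-translates of $K$ are more than $2R$ apart;
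\item if $V,V'\in\Ac$ are disjoint, both meet $B(x,R)$, and both meet $\Gamma'K$, then both meet $K_x$, where $K_x$ is any $\Gamma'$-translate of $K$ nearest to $x$.
\end{enumerate}
\end{lem}

\begin{proof}
By the local-to-global principle for quasigeodesics, there are constants $c,D_0>0$ with the following property.
\begin{itemize}
\item[$(*)$] Suppose a piecewise geodesic in $\Hn$ has all angles at least $\pi/2$, and all its segments except possibly the first and last have length at least $D_0$. Then it is within Hausdorff distance $c$ of the geodesic joining its endpoints.
\end{itemize}
There are finitely many $\Gamma$-orbits of pairs in $\Ac$ within any given distance of each other. So we can choose $L>0$ such that
\begin{equation}\label{eq:overlap}
\operatorname{diam}\bigl(\Nc_{2R+3c}(V)\cap\Nc_{2R+3c}(V')\bigr)<L
\quad\text{for all disjoint }V,V'\in\Ac .
\end{equation}
Put $D=D_0+2L+2R$. We pass to finite index subgroups three times.

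\step{Step (1): Colors.} Choose finitely many hyperplanes of $\Ac$ which represent all $\Gamma$-orbits of hyperplanes, and all $\Gamma$-orbits of pairs at distance at most $2R$. Apply the last assertion of Lemma \ref{lem:cosets} to them with $r=D_0+2c$, and let $\Gamma_1\lhd\Gamma$ be the resulting subgroup. Call the finitely many $\Gamma_1$-orbits in $\Ac$ \emph{colors}. An element $\gamma\in\Gamma_{V'}\Gamma_V$ satisfies $d(\gamma V,V')=d(V,V')$. Using this and normality, we obtain:
\begin{itemize}
\item[(i)] distinct hyperplanes of the same color are more than $D_0+2c$ apart;
\item[(ii)] if $V,V'\in\Ac$ are disjoint and $d(V,V')\le2R$, then every hyperplane with the color of $V$ is disjoint from every hyperplane with the color of $V'$.
\end{itemize}
Two colors satisfying the conclusion of (ii) will be called \emph{disjoint}.

\step{Step (2): Separating the translates of $K$.} Let $\Delta_1=(\Gamma_1)_K$ and let $\Vc$ be the set of hyperplanes of $\Ac$ meeting $K$. It consists of finitely many $\Delta_1$-orbits. Apply the last assertion of Lemma \ref{lem:cosets} in $\Gamma_1$, with $r=D$, to $K$ and to representatives of these orbits. Let $\Gamma_2$ be the product of the resulting normal subgroup with $\Delta_1$. Since $\Delta_1$ preserves both $K$ and $\Vc$, we obtain:
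\begin{itemize}
\item[(iii)] distinct $\Gamma_2$-translates of $K$ are more than $D$ apart;
\item[(iv)] a hyperplane of $\Gamma_2\Vc$ within distance $D$ of $K$ meets $K$.
\end{itemize}
For a color $a$, form the union of $\Gamma_2K$ with all hyperplanes of $\Gamma_2\Vc$ of color $a$, and let $Z_a$ be the component containing $K$. The components of this union form a locally finite family, so $J_a=(\Gamma_2)_{Z_a}$ acts cocompactly on $Z_a$. We claim that $J_a$ is quasiconvex, and that for disjoint colors $a,b$,
\begin{equation}\label{eq:nearK}
x\in\Nc_R(Z_a)\cap\Nc_R(Z_b)\quad\Longrightarrow\quad d(x,K)<L+R .
\end{equation}
We use a broken geodesic argument, as in the convex combination theorem of \cite{BC}.

Let $p\in K$ and $z\in Z_a\setminus K$. By (i) and (iii) there is a sequence
\[
K=K_0,\ V_1,\ K_1,\ \dots,\ V_m,\ K_m\ni z
\]
of subsets of $Z_a$ in which consecutive terms meet. Here each $V_i$ is a hyperplane of color $a$, and each $K_i$ is a $\Gamma_2$-translate of $K$, except that $K_m$ is allowed to be the point $\{z\}$. Take $m$ minimal, so that the $V_i$ are distinct and $K_{i-1}\cap K_i=\emptyset$. Let $\sigma_i=[s_i,t_i]$ be the shortest segment from $K_{i-1}$ to $K_i$. Its length exceeds $D$ unless $K_i=\{z\}$.

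Pick $u\in V_i\cap K_{i-1}$ and $u'\in V_i\cap K_i$. By convexity of $K_{i-1}$ and $K_i$, the path with vertices $u,s_i,t_i,u'$ has angles at least $\pi/2$ (segments of length zero are omitted). So $(*)$ gives $\sigma_i\subset\Nc_c(V_i)$, and then (i) gives $d(t_i,s_{i+1})>D_0$. Therefore $(*)$ also applies to the path with vertices
\[
p,\ s_1,\ t_1,\ s_2,\ \dots,\ s_m,\ t_m,\ z .
\]
This path lies in $\Nc_c(Z_a)$, so $[p,z]\subset\Nc_{2c}(Z_a)$. The same inclusion is obvious for $z\in K$. Since $Z_a$ lies in a bounded neighborhood of $J_ap$, the group $J_a$ is quasiconvex.

To prove \eqref{eq:nearK}, suppose that $x\in\Nc_R(Z_a)\cap\Nc_R(Z_b)$ and $d(x,K)\ge L+R$. In the construction above, take $p$ to be the point of $K$ nearest to $x$, and take $z\in Z_a$ with $d(x,z)\le R$. Then $\sigma_1$ has length at least $L$, and
\[
\sigma_1\subset\Nc_c([p,z])\subset\Nc_{c+R}([p,x]).
\]
Parametrize $\sigma_1$ and $\rho=[p,x]$ by arclength, starting on $K$. On both segments the parameter equals the distance to $K$. It follows that $d(\sigma_1(t),\rho(t))\le2c+2R$ for $0\le t\le L$, so $\rho([0,L])\subset\Nc_{2R+3c}(V_1)$. In the same way $\rho([0,L])$ lies in the $(2R+3c)$-neighborhood of a hyperplane of color $b$. This contradicts \eqref{eq:overlap}, and the claim is proved.

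\step{Step (3): Connected intersections.} Apply Lemma \ref{lem:cosets} in $\Gamma_2$ to the sets $Z_a$, with $r=2R$. Let $\Gamma'$ be the subgroup given by its first assertion. Property (1) follows from (iii).

Let $V,V',x$ be as in (2). The colors $a$ of $V$ and $b$ of $V'$ are disjoint by (ii), and $V,V'\in\Gamma'\Vc$. After translating by an element of $\Gamma'$, we have $V'\subset Z_b$ and $V\subset\gamma Z_a$ for some $\gamma\in\Gamma'$. As $d(\gamma Z_a,Z_b)\le2R$, we can write $\gamma=h_bh_a$ with $h_b\in\Gamma'\cap J_b$ and $h_a\in\Gamma'\cap J_a$. After translating by $h_b^{-1}$, we have $V\subset Z_a$ and $V'\subset Z_b$. Now $d(x,K)<L+R$ by \eqref{eq:nearK}, so $K_x=K$ by (iii). Both $V$ and $V'$ come within $L+2R\le D$ of $K$, and by (iv) they meet it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:network}]
Fix $o\in\Hn$ and $r_0$ such that the $\Gamma$-translates of $B(o,r_0)$ cover $\Hn$. We work in the ball model centered at $o$. The translates of $K$ are convex and locally finite. Hence, for every $\varepsilon>0$, all but finitely many of them lie in a half-space of Euclidean diameter less than $\varepsilon$.

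A \emph{twin} is a pair of disjoint rational hyperplanes. By density, every nonempty open set of hyperplanes contains a twin. We will make finitely many choices of twins, and then use Lemma \ref{lem:sparse} to keep one hyperplane from each twin that we need.

\step{Step (1): Twins near every point.} There is a finite set $\mathcal T$ of twins with the following property. Let $x\in B(o,r_0)$ and let $K'$ be a $\Gamma$-translate of $K$, with $x\notin K'$ in case (b). Then some twin of $\mathcal T$ is disjoint from $K'$ and, in case (b), lies on the same side of $K'$ as $x$.

To see this, start with two twins at positive Euclidean distance from each other. All but finitely many $K'$ lie in a half-space which misses $B(o,r_0)$ and one of these twins. For each remaining translate $K'=gK$, and each of the one or two components of $g\Omega(\Delta)$, add a twin in a small Euclidean neighborhood of a point of that component.

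Let $\Ac_1$ be the union of the $\Gamma$-orbits of the hyperplanes occurring in $\mathcal T$. Choose $R_1$ so that each hyperplane occurring in $\mathcal T$ meets $B(x,R_1)$ for all $x\in B(o,r_0)$.

\step{Step (2): Chains.} A \emph{chain} from $V$ to $V'$ is a sequence of twins $T_1,\dots,T_k$ such that both members of $T_1$ cross $V$, each member of $T_i$ crosses each member of $T_{i+1}$, and both members of $T_k$ cross $V'$.

If $\alpha\subset\Sn$ is an arc from $\partial V$ to $\partial V'$, then every neighborhood of $\alpha$ in the closed ball contains such a chain. Indeed, take round spheres in $\Sn$ of one small radius, centered at closely spaced distinct points of $\alpha$ including its endpoints. Consecutive spheres cross, the first crosses $\partial V$, and the last crosses $\partial V'$. Crossing is an open condition, so the hyperplane bounded by each sphere can be replaced by a nearby twin.

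We claim that there is a finite set $\mathcal C$ of chains with the following property. Let $V,V'\in\Ac_1$ meet $B(o,r_0+R_1+1)$. Let $K'$ be a $\Gamma$-translate of $K$ which is disjoint from $V\cup V'$ and, in case (b), does not separate $V$ from $V'$. Then some chain of $\mathcal C$ from $V$ to $V'$ is disjoint from $K'$.

There are finitely many pairs $V,V'$ to consider. For each pair choose two disjoint arcs from $\partial V$ to $\partial V'$, and hence two chains at positive Euclidean distance from each other. All but finitely many $K'$ miss one of the two. Let $K'=gK$ be one of the remaining translates satisfying the hypothesis. Neither $\partial V$ nor $\partial V'$ is contained in $g\Lambda(\Delta)$, since $K'$ is the convex hull of that set. So each contains a point of $g\Omega(\Delta)$. These two points lie in the same component of $g\Omega(\Delta)$: in case (a) there is only one, and in case (b) the hyperplanes $V,V'$ are on the same side of $K'$. An arc in that component gives a chain disjoint from $K'$, which we add to $\mathcal C$. This proves the claim.

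\step{Step (3): The family $\Gc$.} Let $\Ac$ be the union of $\Ac_1$ and the $\Gamma$-orbits of the hyperplanes occurring in $\mathcal C$. Choose $R\ge R_1$ so that each hyperplane occurring in $\mathcal C$ meets $B(x,R)$ for all $x\in B(o,r_0)$. Let $\Gamma'$ be given by Lemma \ref{lem:sparse}. Then (1) holds.

Call a hyperplane of $\Ac$ \emph{good} if it is disjoint from $\Gamma'K$. By Lemma \ref{lem:sparse}(2):
\begin{itemize}
\item[$(**)$] if both members of a twin belong to $\Ac$, meet $B(x,R)$ and miss $K_x$, then at least one of them is good.
\end{itemize}
For $x\in U$, let $S(x)$ be the set of good hyperplanes of $\Ac_1$ which lie in $U$ and meet $B(x,R_1)$. Pick $g\in\Gamma$ with $gx\in B(o,r_0)$.

Apply Step (1) to $gx$ and $gK_x$, translate back by $g^{-1}$, and use $(**)$. This gives a good hyperplane $V\in\Ac_1$ meeting $B(x,R_1)$. In case (b) it is on the same side of $K_x$ as $x$, and by Lemma \ref{lem:sparse}(1) no other $\Gamma'$-translate of $K$ meets $B(x,R_1)$. So $V\subset U$ in both cases, and $S(x)\ne\emptyset$.

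Next let $y\in U$ with $d(x,y)\le1$, and let $V\in S(x)$ and $V'\in S(y)$. Step (2) applies to $gV$, $gV'$ and $gK_x$. Translate the resulting chain back by $g^{-1}$ and use $(**)$ to select a good member of each of its twins. This shows that $V$ and $V'$ lie in the same component of the union of all good hyperplanes.

Since $U$ is convex, all the hyperplanes of all the sets $S(x)$, $x\in U$, lie in a single such component. It is $\Gamma'_U$-invariant, because $\gamma S(x)=S(\gamma x)$ for $\gamma\in\Gamma'_U$. It is connected, meets $U$ and misses $\Gamma'K$, so it lies in $U\setminus\Gamma'K$. Let $\Gc$ be the set of good hyperplanes which it contains.
\end{proof}

\section{Virtual fibers}\label{sec:fibers}

The homomorphism to $\Z$ will come from two known theorems. The first is about Dehn filling.

\begin{thm}\label{thm:filling}
Let $G$ be a torsion free, virtually compact special hyperbolic group, and let $P<G$ be malnormal and quasiconvex.
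\begin{enumerate}
\item \textnormal{[Wise \cite{Wise}; see also \cite{AGM16}]} There is a finite index subgroup $\dot P\le P$ such that $G/\langle\!\langle P'\rangle\!\rangle$ is virtually special for every finite index normal subgroup $P'\lhd P$ contained in $\dot P$.
\item \textnormal{[Agol--Groves--Manning \cite[Proposition 4.4]{AGM09}]} Let $H<G$ be quasiconvex and meet every conjugate of $P$ trivially. There is a finite set $F\subset P\setminus\{1\}$ such that $H$ injects into $G/\langle\!\langle P'\rangle\!\rangle$ for every $P'\lhd P$ disjoint from $F$.
\end{enumerate}
\end{thm}

\noindent Part (1) is the malnormal special quotient theorem. Part (2) is the case of the cited proposition in which $H$ has no peripheral subgroups, so that the induced filling of $H$ is $H$ itself. An earlier statement of this kind, for a high power of a suitable element in a hyperbolic lattice, is \cite[Proposition 2.1]{GSS}.

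The second theorem concerns RFRS groups. All we need to know about this class is that virtually special groups are virtually RFRS \cite{Agol08,HW08}. For a homomorphism $\psi\colon Q\to\Z$, the \emph{Novikov ring} $\Nov(Q,\psi)$ consists of the formal sums of elements of $Q$, with rational coefficients, whose support meets each set $\{\psi\le t\}$ in a finite set.

\begin{thm}\label{thm:kielak}
\textnormal{[Kielak \cite[Theorem 5.2]{Kielak}; see also \cite[Theorem 7.1]{OS}]}
Let $Q$ be an infinite finitely generated RFRS group. Let $C_*$ be a finite chain complex of finitely generated free $\Q[Q]$-modules whose $\ell^2$-Betti numbers vanish in degrees $0$ and $1$. Then there are a finite index subgroup $Q_1\le Q$ and a homomorphism $\psi\colon Q_1\to\Z$ such that both complexes
\[
\Nov(Q_1,\pm\psi)\otimes_{\Q[Q_1]}C_*
\]
have zero homology in degrees $0$ and $1$.
\end{thm}

Together they allow us to fiber many subgroups at once while killing another.

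\begin{cor}\label{cor:character}
Let $G$ and $P$ be as in Theorem \ref{thm:filling}. Let $H_1,\dots,H_m<G$, $m\ge1$, be infinite quasiconvex subgroups with $b_1^{(2)}(H_i)=0$, each meeting every conjugate of $P$ trivially. There are a finite index subgroup $G_1\le G$ and a homomorphism $\chi\colon G_1\to\Z$ such that, for all $g\in G$ and all $i$:
\begin{enumerate}
\item $\chi$ vanishes on $G_1\cap gPg^{-1}$;
\item the restriction of $\chi$ to $G_1\cap gH_ig^{-1}$ is nonzero and has finitely generated kernel.
\end{enumerate}
\end{cor}

\begin{proof}
The group $P$ is residually finite. So by Theorem \ref{thm:filling} there is a finite index subgroup $P'\lhd P$ such that $Q=G/\langle\!\langle P'\rangle\!\rangle$ is virtually special and every $H_i$ injects into $Q$. We regard the $H_i$ as subgroups of $Q$. Each is torsion free and hyperbolic, so there is a finite free resolution $C^i_*$ of $\Q$ over $\Q[H_i]$. Set
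\[
C_*=\bigoplus_{i=1}^m\Q[Q]\otimes_{\Q[H_i]}C^i_* .
\]
Over a finite index subgroup $Q_1\le Q$ this complex splits, with one summand for each $i$ and each double coset $Q_1qH_i$. The summand is induced from a free resolution of $\Q$ over the group $H=Q_1\cap qH_iq^{-1}$. We have $b_0^{(2)}(H)=b_1^{(2)}(H)=0$, and induction preserves $\ell^2$-Betti numbers. Hence Theorem \ref{thm:kielak} applies to $C_*$ over a finite index RFRS subgroup of $Q$. Let $Q_1$ and $\psi$ be as in its conclusion.

For each group $H=Q_1\cap qH_iq^{-1}$ we now have $H_j(H;\Nov(Q_1,\pm\psi))=0$ for $j=0,1$. The sums supported on $H$ form a direct summand of $\Nov(Q_1,\pm\psi)$ as a right $\Q[H]$-module, and this summand is $\Nov(H,\pm\psi|_H)$. Therefore
\[
H_j\bigl(H;\Nov(H,\pm\psi|_H)\bigr)=0\qquad(j=0,1).
\]
If $\psi|_H$ were zero, the coefficient ring would be $\Q[H]$ and the homology in degree $0$ would be $\Q$. So $\psi|_H\ne0$. By Sikorav's theorem \cite[Theorem 3.11]{Kielak}, vanishing in degree $1$ places both $\psi|_H$ and $-\psi|_H$ in the Bieri--Neumann--Strebel invariant of $H$. This means that $\ker(\psi|_H)$ is finitely generated \cite{BNS}.

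Let $G_1$ be the preimage of $Q_1$, and let $\chi$ be the pullback of $\psi$. Each group $G_1\cap gH_ig^{-1}$ maps isomorphically to one of the groups $H$ above, which proves (2). The image of $gPg^{-1}$ in $Q$ is finite, which proves (1).
\end{proof}

Both theorems of the introduction rest on the following statement.

\begin{prop}\label{prop:fiber}
Let $n\ge4$, and let $\Delta$, $K$ and $\Gamma'$ be as in Proposition \ref{prop:network}. There are a finite index subgroup $\Gamma''\le\Gamma'$ and a homomorphism $\chi\colon\Gamma''\to\Z$ which vanishes on the stabilizer of every $\Gamma'$-translate of $K$, and whose restriction to $\Gamma''_U$ is nonzero with finitely generated kernel for every $U$ as in Proposition \ref{prop:network}(2).
\end{prop}

\begin{proof}
The group $P=\Gamma'_K$ is quasiconvex. It is malnormal in $\Gamma'$, because distinct $\Gamma'$-translates of $K$ are disjoint. As before, call $V\in\Ac$ good if it misses $\Gamma'K$. For such $V$ the quasiconvex group $\Gamma'_V$ meets every $\Gamma'$-conjugate of $P$ trivially. It is the fundamental group of a closed hyperbolic manifold of dimension $n-1\ge3$, so $b_1^{(2)}(\Gamma'_V)=0$ by \cite{Dodziuk}. If two good hyperplanes $V,V'$ cross, then $\Gamma'_V\cap\Gamma'_{V'}$ acts cocompactly on $V\cap V'$, and so contains an infinite cyclic subgroup. This subgroup is also quasiconvex with $b_1^{(2)}=0$.

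There are finitely many $\Gamma'$-orbits of good hyperplanes and of crossing pairs of them. Apply Corollary \ref{cor:character} to $\Gamma'$ and $P$, taking one group $\Gamma'_V$ for each orbit of good hyperplanes and one of the cyclic subgroups for each orbit of crossing pairs. We obtain $\Gamma''$ and $\chi$, vanishing on the stabilizers of the $\Gamma'$-translates of $K$, such that:
\begin{itemize}
\item[(i)] for every good $V$, the restriction of $\chi$ to $\Gamma''_V$ is nonzero and has finitely generated kernel;
\item[(ii)] for all good $V,V'$ which cross, $\chi$ is nonzero on $\Gamma''_V\cap\Gamma''_{V'}$.
\end{itemize}

Fix $U$, put $G=\Gamma''_U$ and $N=G\cap\ker\chi$, and let $\Gc$ be the family from Proposition \ref{prop:network}. Regard $\Gc$ as a graph by joining two hyperplanes when they cross. The family is locally finite with connected union, so this graph is connected. An element of $\Gamma''$ which carries one hyperplane of $\Gc$ to another, or to itself, preserves $U$. It follows that $G$ has finitely many orbits of vertices and of oriented edges in $\Gc$, and that the stabilizers in $G$ are the groups appearing in (i) and (ii). In particular $\chi|_G\ne0$.

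If $S$ is one of these stabilizers, then $\chi(S)$ has finite index in $\chi(G)$, so $NS$ has finite index in $G$. Thus $N$ also has finitely many orbits of vertices and edges. Its vertex stabilizers are finitely generated by (i). A group acting on a connected graph with finite quotient is generated by finitely many vertex stabilizers and finitely many further elements. Hence $N$ is finitely generated.
\end{proof}

We return to the main theorem.

\begin{mainagain}
Let $\Gamma<\Isom(\Hn)$, $n\ge4$, be a uniform arithmetic lattice of simplest type. For a geometrically finite subgroup $\Delta<\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Delta$ is virtually contained in a virtual fiber of $\Gamma$.
\item $\Delta$ is virtually contained in an infinite finitely generated group which is normal and of infinite index in a finite index subgroup of $\Gamma$.
\item $\Omega(\Delta)$ is nonempty and connected.
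\item $\vcd(\Delta)\le n-2$.
\end{enumerate}
\end{mainagain}

\begin{proof}
We keep the assumptions on $\Gamma$ made in Section \ref{sec:hyperplanes}. If $\Delta$ has finite index then all four conditions fail. If $\Delta$ is trivial then (3) and (4) hold, and (1) and (2) follow from the theorem for an infinite cyclic subgroup. So assume that $\Delta$ is nontrivial and of infinite index. Then $\Omega=\Omega(\Delta)$ is nonempty, and $\Delta$ acts cocompactly on the convex hull $K$ of $\Lambda=\Lambda(\Delta)$.

\step{$(3)\Rightarrow(1)\Rightarrow(2)$.} Apply Proposition \ref{prop:fiber} in case (a), where $U=\Hn$. The kernel of $\chi$ is a virtual fiber containing $\Delta\cap\Gamma''$. A virtual fiber is infinite, since $\Gamma$ is not virtually cyclic, so (1) implies (2).

\step{$(2)\Rightarrow(3)$.} Passing to finite index subgroups, we may assume that $\Delta\le N\lhd\Gamma$, where $N$ is finitely generated and both $N$ and $\Gamma/N$ are infinite. Join a point of $\Hn$ by segments to its images under a finite generating set of $N$, and let $Z$ be the $N$-orbit of the union of these segments. Then $Z$ is connected. It accumulates on all of $\Sn$, because $\Lambda(N)=\Lambda(\Gamma)$. Both $Z$ and $K$ have compact image in $\Hn/N$, on which the infinite group $\Gamma/N$ acts properly. So $\gamma Z\cap K=\emptyset$ for some $\gamma\in\Gamma$.

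The set $\gamma Z\cup\Omega$ lies between $\gamma Z$ and its closure, and is therefore connected. The nearest point projection $\pi\colon\Hn\to K$ extends continuously to $\Omega$. Sending $y$ to the endpoint of the ray from $\pi(y)$ through $y$ defines a retraction of $(\Hn\setminus K)\cup\Omega$ onto $\Omega$. It maps $\gamma Z\cup\Omega$ onto $\Omega$, so $\Omega$ is connected.

\step{$(3)\Leftrightarrow(4)$.} The group $\Delta$ is torsion free and hyperbolic, with boundary $\Lambda$. Its cohomological dimension is the largest $k$ such that $H^k(\Delta;\Z\Delta)\ne0$. By \cite{BeMe} and Alexander duality in $\Sn$,
\[
H^k(\Delta;\Z\Delta)\cong\check H^{k-1}(\Lambda)\cong\widetilde H_{n-1-k}(\Omega),
\]
where the \v Cech cohomology is reduced. These groups vanish for $k\ge n$. The group with $k=n-1$ vanishes exactly when $\Omega$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
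Let $\Gamma\le\pi_1M$ be a finite index subgroup as in Section \ref{sec:hyperplanes}, let $K$ be a hyperplane covering $\Sigma$, and put $\Delta=\Gamma_K$. Apply Proposition \ref{prop:fiber} in case (b). The $\Gamma'$-translates of $K$ are disjoint, so they project to disjoint embedded elevations of $\Sigma$ in $\Hn/\Gamma''$. Each piece obtained by cutting along them has the form $X=\overline U/\Gamma''_U$ for a component $U$ of $\Hn\setminus\Gamma'K$. The restriction of $\chi$ to $\pi_1X=\Gamma''_U$ has infinite cyclic image and finitely generated kernel. Each boundary subgroup stabilizes a $\Gamma'$-translate of $K$, and so lies in the kernel.
\end{proof}

\begin{remark}
The hypothesis $n\ge4$ is used to make the first $\ell^2$-Betti number of a hyperplane stabilizer vanish, and the argument gives nothing for $n=3$. Finite generation is also the only finiteness property it yields. We do not know whether the kernels can be chosen finitely presented when $n$ is large, and we make no claim about topological fibrations over the circle.
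\end{remark}

\end{document}
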